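# Minimum-Weight Triangulation: a PTAS, and an Integrality Gap Below 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best polynomial-time approximation ratio known for minimum-weight triangulation (MWT) has been 4.575. The best bound on the integrality gap of the triangle LP of Dantzig et al. (1985) has been a huge constant, due to Yousefi and Young. We prove that (i) MWT has a polynomial-time approximation scheme, and (ii) the integrality gap of the LP is less than 4.96. Neither result assumes general position.

## 1. Introduction

Given $n$ points in the plane, MWT asks for a triangulation of least total edge length. It is one of the problems left unclassified by Garey and Johnson [7], and Mulzer and Rote proved it NP-hard [12]. For a simple polygon, dynamic programming solves it in cubic time [8, 10].

For point sets, the ratio achievable in polynomial time has fallen from $O(\log n)$ [13] to a very large constant [11], then to 21, or 14 in expectation [14], and most recently to 4.575 [2]. Remy and Steger reach $1+\varepsilon$ in quasi-polynomial time [15]. Whether there is a polynomial-time approximation scheme (PTAS) has remained open.

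**The triangle LP.** The LP of Dantzig, Hoffman and Hu [3, 6] has a variable $X_t\ge0$ for each empty triangle $t$. It requires that
$$\sum_{t\ni p}X_t=1\quad\text{for every generic point $p$ of the convex hull.}\tag{1}$$
A feasible solution is a *fractional triangulation*. Constraint (1) implies that the triangles on the two sides of an interior edge $e$ have equal total weight, which we call $X_e$. On the boundary of the hull, $X_e=1$. The objective is $c(X)=\sum_e|e|X_e$.

Yousefi and Young [16] bound the integrality gap by $54(\lambda+1)$, where $\lambda$ is a very large constant from [11]. They ask for a smaller gap and a better approximation ratio, conceivably a PTAS.

**First new result: MWT has a PTAS.** We compute a $(1+\varepsilon)$-approximation in time $n^{2^{O(1/\varepsilon^3)}}$.

The difficulty is that scales interact. One short edge can hide a vertex from two distant reflex chains and thereby nearly double the length of many long edges. So the short edges cannot simply be chosen first. We show that in some near-optimal triangulation this interaction has bounded description: in any disk, a bounded number of edges suffice to keep short edges out of the way of *all* long ones. A dynamic program can guess these edges.

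**Second new result: integrality gap is below 4.96.** We construct a random triangulation whose expected length is less than $4.96\,c(X)$ for every fractional triangulation $X$. The ratios in [2, 14] are stated relative to integer triangulations, so they do not by themselves bound the gap.

**Remarks.** The shifted quadtree of Section 2 comes from Arora [1], and Remy and Steger [15] applied this approach to MWT. Our exchange lemma adapts Keil's retriangulation argument for the $\beta$-skeleton [9]. Lemma 2.4 is a weak form of the diamond property of Das and Joseph [4], proved here for a rounded length.

Section 3 uses the multiscale framework of Raghvendra and Wessels [14] as refined by Azizeddin, Mahmoudkhan and Mohammadkhani [2]. Maximal graphs, pockets, corner cuts and the random phase are theirs. We add a count that is valid for fractional solutions, and we fill the pockets in order of length. The idea behind the count, assigning each triangle to one face, is related to the transposals of [16].

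**Open problems.** We do not determine the integrality gap. The known lower bound is barely above 1 (see [16]), and our upper bound is slightly larger than the ratio of [2]. Our PTAS does not use the LP, and we do not know whether lift-and-project drives the gap to 1.

**Definition 1.1.** Fix a set $V$ of $n$ points, not all collinear, with diameter $\Delta$ and MWT length $\mathrm{OPT}\ge\Delta$. A *potential edge* joins two points of $V$ and has no point of $V$ in its interior. The *hull edges*, forming the set $E$, are the potential edges on the boundary of the convex hull. Two segments *cross* if they are not parallel and their interiors meet.

A *graph* $G$ is a set of noncrossing potential edges that contains $E$. It has $|G|$ edges, of total length $\|G\|$. A *diagonal* is a potential edge that is not in $G$ and crosses no edge of $G$.

The *faces* of $G$ are the components of the hull minus $G$ and $V$. A *corner* is an angle of a face at a point of $V$. It lies between two *sides*, unless the point is isolated, and it is *convex* if its angle is less than $\pi$.

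A face is *finished* if it is a triangle containing no point of $V$ except its three vertices. All other faces are *unfinished*, as are their corners and the points having such corners. For a set $Z$, let $Z^x$ be the set of points within distance $x$ of $Z$. Let $\mathrm{unf}(G,Z)$ be the number of unfinished corners of $G$ at points of $Z$.

**Fact 1.2.** *Suppose $G$ has no diagonal of length at most $\ell$.*

*(a) If an unfinished convex corner has sides $va,vb$ of length at most $\ell$, then the triangle $avb$ (its* ear*) lies in the face and $ab$ is a diagonal. Hence $|ab|>\ell$, and the angle exceeds $60^\circ$.*

*(b) Take a path of length at most $\ell$ between two corners within a face, and pull it taut. The result runs along the boundary of the face and passes through no convex corner.*

*Proof.* (a) If the triangle contained other points of $V$, the one farthest from the line $ab$ would give a diagonal from $v$ of length at most $\ell$. (b) The taut path consists of potential edges of length at most $\ell$ that cross nothing, so they belong to $G$. ∎

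## 2. MWT has a PTAS

**Theorem 2.1.** *For every $\varepsilon>0$, a deterministic algorithm finds a triangulation of length at most $(1+\varepsilon)\mathrm{OPT}$ in time $n^{2^{O(1/\varepsilon^3)}}$.*

We assume $\varepsilon\le1/100$ and prove the ratio $1+O(\varepsilon)$. The proof has four parts: (i) finding a well-structured near-optimal triangulation, (ii) showing how to repair partial solutions, (iii) describing the algorithm, and (iv) bounding its cost.

### 2.1. Part (i): a few edges shield all long edges

**Lemma 2.2 (shields).** *There are $\mu=O(\varepsilon^{-2})$, $h=\varepsilon^{-O(1)}$ and a triangulation $T$ with $\|T\|\le\mathrm{OPT}/(1-\varepsilon)$ such that every disk $N$, of any radius $r$, has a* shield. *This is a set of at most $h$ edges of $T$, each longer than $r$, with the following property: every potential edge inside $N$ that crosses an edge of $T$ of length at least $\mu r$ also crosses an edge of the shield.*

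We obtain $T$ by minimizing a rounded length, under which long edges do not notice small movements of their ends.

Let $\mathcal D$ be a set of $O(1/\varepsilon)$ unit vectors, closed under negation, with every direction within angle $\varepsilon$ of one of them. Let $M=\lceil8/\varepsilon\rceil$. For $u\in\mathcal D$ and $s$ an integer power of 2, put $[p]_{u,s}=\lfloor\langle p,u\rangle/s\rfloor$. Choose the origin here so that $\langle p,u\rangle/s$ is never an integer for $p\in V$. Define
$$d(p,q)=\max_{u,s}\ s\cdot\min\bigl\{M,\ \bigl|[p]_{u,s}-[q]_{u,s}\bigr|-1\bigr\}.$$
Each term is at most $\min\{Ms,|\langle p-q,u\rangle|\}$. Conversely, take $u$ within $\varepsilon$ of the direction of $pq$, let $x=|\langle p-q,u\rangle|$, and take $x/M\le s<2x/M$. This term is at least $x-2s$. Thus
$$(1-\varepsilon)|pq|\le d(p,q)\le|pq|.$$
Also, $d$ is no larger on two points in the convex hull of a set than its maximum over pairs from that set.

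Let $T$ minimize $\sum_{e\in T}d(e)$. It has the required length, and it remains to construct the shields.

Fix $N$, and choose the unit of length so that its radius is $\theta$, a constant fixed below. We set $\mu=60/\theta$, so the edges to be shielded are those of length at least 60 that meet $N$. Direct each toward an endpoint at distance at least 30 from one of its points in $N$. Sort them by direction into $O(1/\theta)$ classes. It suffices to shield one class.

Measure abscissa and height from the centre of $N$, with axes such that the edges of the class point right and have slope at most $\theta$ in absolute value. Each of them spans the abscissas $[1,26]$. There it stays in the *slab* of heights $[-\eta,\eta]$, where $\eta=28\theta$.

Call $(u,s)$ *relevant* if $u$ is within $45^\circ$ of rightward and $s\ge1/(2M)$. Write $p\preceq q$ if $[p]_{u,s}\le[q]_{u,s}$ for all relevant pairs. This holds whenever $q$ is to the right of $p$ on a line of slope at most 1 in absolute value.

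The equivalence classes of $\preceq$ are convex, and we call them *tiles*. They are cut out by lines within $45^\circ$ of vertical. Whatever the unit and the axes, at most $m=O(\varepsilon^{-2})$ of these lines meet the square $[-30,30]^2$.

Put $\theta=1/(2000m)$. Then $6\eta<1/10$, and the lines meet the slab in a set of abscissas of measure at most $2\eta m<1$. So every unit interval in $[1,26]$ contains the abscissa of a *gate*: a vertical segment across the slab that lies in one tile. We choose gates to avoid the abscissas of $V$.

**Lemma 2.3 (exchange).** *There is no potential edge $ab\notin T$ such that the edges $e_i=y_iz_i$ of $T$ that it crosses, with $y_i$ the left end, satisfy all of the following.*

1. *The point $a$ is above, and $b$ is below, the line through each $e_i$. Their heights differ by at most $1/10$.*
2. *Each $e_i$ has slope at most $1/10$ in absolute value, $|e_i|\ge1$, and $0.99|e_i|>|ab|$.*
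3. *For each $i$, we have $y_i\preceq a\preceq z_i$ and $y_i\preceq b\preceq z_i$.*

*Proof.* Suppose $ab$ is such an edge. We first claim that
$$d(p,q)\le\max\{d(e_i),d(e_j)\}\qquad\text{for }p,q\in\{y_i,y_j,a,b\}.\tag{2}$$
Suppose not, and let $L=\max\{|e_i|,|e_j|\}$. Then $|pq|\ge d(p,q)>0.99L$, while the heights of $p$ and $q$ differ by at most $0.3L$. So $pq$ is within $18^\circ$ of horizontal. A pair $(u,s)$ attaining $d(p,q)$ has $s\ge d(p,q)/M$ and has $\pm u$ within $9^\circ$ of $pq$. We may therefore take it to be relevant.

Say $[p]_{u,s}<[q]_{u,s}$. By condition 3, one of $e_i,e_j$ is an edge $yz$ with $y\preceq p$ and $q\preceq z$. Then $d(y,z)\ge d(p,q)$, a contradiction. This proves (2). The same holds for the right ends.

The segment $ab$ cuts the union of the triangles it crosses into two polygons. Apart from $a$ and $b$, one has the $y_i$ as vertices and the other has the $z_i$. (A point may occur as several vertices.) Give each such vertex $p$ the weight $\omega(p)$, the least $d(e_i)$ among the edges $e_i$ that end there.

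Triangulate each polygon recursively. A subproblem has a *base*, initially $ab$, and a set of other vertices whose edges $e_i$ cross the base. Take its vertex $p$ of least weight. Among its vertices in the triangle spanned by $p$ and the base, take one, $p'$, nearest to the line through the base.

The triangle spanned by $p'$ and the base contains no other vertex. No side of the polygon enters it, as that side would cross the base or an edge $e_i$ from $p'$. Cut this triangle off, and use its other two sides as the bases of the remaining subproblems.

By induction, the base of a subproblem lies in the convex hull of $a$, $b$ and the vertices whose weight is at most the least weight in that subproblem. By (2), the base opposite each apex $p'$ has $d\le\omega(p')$.

The $e_i$ form a tree on the weighted vertices. Root it at the apex over $ab$ in the first polygon. For every other vertex, match its parent edge with the base opposite that vertex. This is a bijection from the removed edges to the new ones. It never increases $d$, and by condition 2 it strictly decreases $d$ at $ab$. This contradicts the choice of $T$. ∎

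**Lemma 2.4.** *Order the edges of the class by height. At most one gap between consecutive edges contains a point of $V$ with abscissa in $[7,20]$.*

*Proof.* Suppose two gaps contain such points, and let $e^*$ be an edge of the class between the two points. For $j=1,2,3$, pick gates with abscissas in $[2j-1,2j]$ and in $[19+2j,20+2j]$. Let $W_j$ be the interval between them.

List by height the edges of $T$ that meet a generic vertical line over $[7,20]$. The $j$th *run* is the longest stretch of this list that contains $e^*$ and consists of edges spanning $W_j$. It cannot extend past either of the two points, because the triangles of $T$ are empty. So the triangles just above and below it have apexes $a,b$ in the slab, with abscissas in $W_j$.

The segment $ab$ crosses exactly the edges of the run. Condition 1 of Lemma 2.3 holds, and condition 3 holds because these edges pass through both gates.

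Say an edge *fits* $W_j$ if it spans $W_j$ and extends less than 1 beyond each gate. It then spans neither of the other two intervals. If two runs each had a fitting edge above $e^*$, the lower of these edges would belong to both runs, which is impossible. The same holds below $e^*$.

So some run has no fitting edge. Its edges have length at least $|W_j|+1$, while $|ab|\le|W_j|+2\eta$ and $|W_j|\le25$. Thus condition 2 holds too, contradicting Lemma 2.3. ∎

The class therefore splits into at most two groups, such that the trapezoid over $[7,20]$ between the top and bottom edges of a group contains no point of $V$. It suffices to shield one group.

Every edge of $T$ that meets the trapezoid spans $[7,20]$. Call these edges $f_1,f_2,\dots$ from top to bottom, and call their left ends $y_1,y_2,\dots$ *tails*. Consecutive $f_i$ bound a common triangle, so the tails form a chain of edges of $T$.

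Colour each tail of abscissa at least $-1$ by its tile. These tails have height in $[-3\eta,3\eta]$. Give all other tails the colour *far*. There are $O(m^2)$ colours.

**Lemma 2.5.** *If $y_i$ and $y_j$ have the same colour, other than far, then no $f_l$ with $i<l<j$ crosses $y_iy_j$.*

*Proof.* Let $\Gamma$ be the closed quadrilateral bounded by $y_iy_j$, $f_i$, $f_j$ and the vertical line at abscissa 7. An edge $f_l$ with $i<l<j$ crosses $y_iy_j$ exactly when its tail is outside $\Gamma$.

Suppose there are such edges, and take a maximal run of consecutive ones. Let $a$ and $b$ be the tails just before and after the run. They lie in $\Gamma$, so they are the apexes of the triangles just above and below the run.

Each edge of the run splits $\Gamma$ into a part above its line, containing $a$, and a part below, containing $b$. The chain edges joining $a$ and $b$ to the run must meet $y_iy_j$. So the line $y_iy_j$ separates the run's tails from $a$ and $b$, which may lie on it. Hence $ab$ crosses exactly the edges of the run.

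Let $\Theta$ be the tile containing $y_iy_j$. The run's tails are $\preceq\Theta$. The vertices of $\Gamma$ are $\succeq\Theta$, and so are $a$ and $b$. Both are also $\preceq$ the points of the run at abscissa 20. Finally, the run's edges have length at least 13, while $|ab|\le8+6\eta$. This contradicts Lemma 2.3. ∎

*Proof of Lemma 2.2.* Any two colours are separated by a line within $45^\circ$ of vertical, and the colour on its right is not far. Suppose the colour sequence contained an alternation $c,c',c,c'$ as a subsequence. Then a tail to the left of this line would come between two tails of the colour on the right. It would lie outside their quadrilateral, contradicting Lemma 2.5.

A sequence on $k$ symbols with no such alternation has at most $2k-1$ maximal constant blocks [5]. Put the first and last $f_i$ of each block into the shield.

Suppose a potential edge $g\subset N$ crosses some $f_l$ but no edge of the shield. The triangles between the first and last edges of $f_l$'s block form a polygon without interior vertices. The piece of $g$ in this polygon that crosses $f_l$ must have both ends on the chain of tails.

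For a far block this is impossible, because its chain lies to the left of $N$. Otherwise the piece and part of the chain bound a polygon, which has a convex angle at some tail $y$ interior to that part. An edge $f_i$ leaving $y$ through this angle crosses the segment joining $y$'s two neighbours on the chain. This contradicts Lemma 2.5.

Over all classes and groups, the shield has $O(m^2/\theta)$ edges, each of length at least $13>\theta$. ∎

### 2.2. Part (ii): repairing a partial solution

The next lemma says that, up to constant factors, the choice of short edges does not affect how much can be finished using short edges.

**Lemma 2.6 (repair).** *There is an absolute constant $C$ with the following property. Let $G$ and $B$ be graphs with the same edges of length more than $\rho$. In polynomial time, one can add edges of length at most $600\rho$ to $G$ so that the resulting graph $H$ satisfies, for every set $Z$,*
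$$\mathrm{unf}(H,Z)\le C\cdot\mathrm{unf}(B,Z^{600\rho}).$$

*Proof.* Put $\ell=200\rho$, and proceed in four steps.

1. Add every edge of $B$ that crosses no edge of $G$.
2. From each end of each remaining edge of $B$, follow the edge to its first crossing with an edge $s$ of $G$. Call this segment a *stub of $s$*. Let $K_s$ be the convex hull of $s$ and its stubs, which has diameter at most $3\rho$. A diagonal is *$s$-admissible* if it lies in $K_s$ and crosses only stubs of $s$. Add admissible diagonals as long as possible.
3. Add diagonals of length at most $\ell$ as long as possible.
4. Triangulate each face of diameter at most $3\ell$.

Call a finished triangle of $B$ *small* if its sides are at most $2\rho$, and *big* otherwise. *Every big triangle is a face of $H$.* Indeed, two of its sides exceed $\rho$ and so belong to $G$. Suppose the third is at most $\rho$ and is crossed by an edge of $G$. That edge must end at the opposite vertex, so it is longer than $\rho$ and belongs to $B$, which is impossible. Hence the third side is present after step 1.

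*Claim 1. No edge of $B$ leaves a point through the interior of an unfinished corner of $H$.*

Consider a stub of $s$ starting at $v$. In the graph after step 2, let $g=ab$ be the first edge it meets, at the point $y$. Either $g=s$ or $g$ is $s$-admissible. So $g\subset K_s$, and every stub meeting the interior of $g$ is a stub of $s$.

Among the points of $V\setminus\{v\}$ in the triangle $vya$, let $z$ minimize $\angle yvz$, breaking ties by distance from $v$. An edge or stub crossing $vz$ enters the empty triangle bounded by $vy$, the ray $vz$ and $g$. It cannot cross $vy$, so it must reach $g$. Therefore no edge crosses $vz$, and only stubs of $s$ do. So $vz$ is present after step 2. The same holds for the corresponding segment $vz'$ in the triangle $vyb$.

Every edge of $H$ at $v$ in the convex angle $zvz'$ ends in the triangle $vab\subset K_s$. So the corner containing the stub is convex, with sides at most $3\rho$. By Fact 1.2(a) it is finished. This proves the claim.

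Thus each unfinished corner of $H$ lies within a corner of $B$. Call it *exposed* if that corner of $B$ is unfinished, and *covered* otherwise.

A corner of $B$ contains at most seven exposed corners. At most two have a side longer than $\ell$, and the others have angle more than $60^\circ$. A covered corner lies in a corner of a small triangle, so it is convex and its sides are at most $\ell$.

Call a corner $v_0$ *remote* if the consecutive corners $v_{-3},\dots,v_3$ of its face are all covered. Every other unfinished corner is within three steps, and distance $3\ell$, of an exposed one. So it remains to count remote corners.

Fix a remote corner $v_0$. The seven corners are distinct, since otherwise step 4 would have triangulated the face. By Fact 1.2(b),
$$\text{for }|j|\le2,\text{ a path of length}\le\ell\text{ in the face from }v_j\text{ to a corner ends at }v_{j-1},v_j\text{ or }v_{j+1}.\tag{3}$$
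By Fact 1.2(a), $v_0v_{2}$ and $v_0v_{-2}$ are diagonals, of length at most $2\ell$. Neither can enter the ear cut off by the other. Let $\Sigma$ be the open sector at $v_0$ between them. It is disjoint from both ears.

*Claim 2. The angle of $\Sigma$ is at least $0.1$.*

Suppose not. Grow an isosceles triangle with apex $v_0$ and legs along the two diagonals until its base meets a point $z\in V$. The triangle lies in the face, and its base is shorter than $0.2\ell$.

The end $p$ of the base on $v_0v_2$ is within $\ell/\sqrt2$ of one of $v_0,v_1,v_2$. Otherwise the supplementary angles $v_0pv_1$ and $v_1pv_2$ would both be acute. By (3), the corner at $z$ facing the triangle is one of $v_{-1},\dots,v_3$. Symmetrically, it is one of $v_{-3},\dots,v_1$. But none of $v_{-1},v_0,v_1$ is on the base. This proves the claim.

*Claim 3. If a path from $v_0$ in $\Sigma$ of length at most $\ell/2$ meets $H$ or $V$, its first contact is an interior point of an edge longer than $\ell$.*

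Otherwise, continue along the edge met, if there is one, to its nearer end. By (3), the contact lies on a side of $v_{-1}$, $v_0$ or $v_1$. Those sides lie in the two ears, outside $\Sigma$. This proves the claim.

Fix 400 equally spaced directions. By Claim 2, $\Sigma$ contains the cone of half-angle $0.04$ around one of them, say $u$. The ray from $v_0$ in direction $u$ starts in a small triangle. While it stays in small triangles, it meets no edge longer than $\ell$, so by Claim 3 it meets nothing.

It cannot stay in them for distance $60\rho$. The small triangle reached would lie in $\Sigma$, and walking on to one of its vertices would contradict Claim 3. So the ray leaves the small triangles at a point $x$ on an edge $f\in B\setminus H$, with $|f|\le\rho$. Beyond $f$ lies an unfinished face of $B$. Charge $v_0$ to the pair $(f,u)$.

Suppose another remote corner $v_0'$ is charged to $(f,u)$, with exit point $x'$. The cones of half-angle $0.04$ around $u$ at $x$ and at $x'$ share a point $y$ within $\rho/\sin0.08<13\rho$ of both. The paths $v_0xy$ and $v_0'x'y$ lie in their respective sectors.

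If neither path meets an edge, they join $v_0$ to $v_0'$ with length less than $\ell$. Otherwise, say $xy$ first meets an edge $e$, which is longer than $\ell$. Follow $e$ across the triangle $xx'y$. It cannot cross $f$, as both are in $B$. It cannot end in the triangle, by (3). So it meets $x'y$.

Symmetrically, the first edge met by $x'y$ also meets $xy$. These two edges do not cross, so they coincide. We again get a path from $v_0$ to $v_0'$, now along $e$, of length at most $159\rho<\ell$.

In both cases, (3) gives $v_0'\in\{v_{-1},v_1\}$. So each pair is charged at most three times. Each charged edge $f$ is a side of an unfinished corner of $B$ within $61\rho$ of the charging corner. The lemma follows. ∎

### 2.3. Part (iii): the algorithm

**Scales and cells.** Put $c_0=600^4$ and $P=48c_0C$. Let $K=2^\nu$, where $\nu=\lceil c_1\mu/\varepsilon\rceil$ and $c_1$ is a large absolute constant. Pick $j$ uniformly from $\{0,\dots,\nu-1\}$, and set
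$$r_0=\frac{2^{-j}\varepsilon\Delta}{3600\,c_0\mu Kn},\qquad r_i=K^ir_0,\qquad\sigma_i=2\mu r_i,\qquad\rho_i=600\sigma_i.$$
Then $3nc_0\rho_1\le\varepsilon\Delta$ and $c_0\rho_i\le r_{i+1}$. Let $L=O(\log n)$ be least with $r_{L+1}\ge\Delta$.

For $0\le i\le L$, the *level-$i$ cells* are the squares of a grid of side $K^2r_{i+1}$. The grids are nested. The coordinates of their common origin are uniformly random multiples of $r_0$ in $[0,K^2r_{L+1})$. We use only cells that contain points of $V$. A point of a level-$i$ cell is *deep* if its distance from the cell's boundary exceeds $10r_{i+1}$.

**States.** A *state* of a level-$i$ cell $Q$ is a set of at most $h'=O(hK^4)$ potential edges. A potential edge is *allowed* for $Q$ if it lies in $Q^{2r_{i+1}}$, has length at most $r_{i+1}$, and crosses no edge of the state.

States of $Q$'s children are *compatible* with that of $Q$ if every edge allowed for a child is allowed for $Q$. An allowed non-hull edge is *keepable* if it is longer than $\rho_i$, both its ends are deep in $Q$, and it crosses no edge allowed for a child.

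**The local problem.** Fix a cell $Q$ of level $i\ge1$, its state, and compatible states for its children. Cut the plane by a grid of side $r_i/2$ and by the lines through all edges in these states. In each relatively open piece, of dimension 0, 1 or 2, join the points of $V\cap Q^{2r_{i+1}}$ by a path in lexicographic order. Let $A$ consist of these paths and $E$. The path edges have length at most $r_i$ and cross no edge of any of the states.

A *local solution* is a graph $B\supseteq A$ whose non-hull edges are all allowed, and are keepable if longer than $\rho_i$. The latter edges are *kept*. Its cost is
$$\varphi(B)=\sum_{e\text{ kept}}\bigl(|e|+P\rho_i\bigr)+P\rho_{i+1}\cdot\mathrm{unf}(B,Q^{r_{i+1}}).$$

**Lemma 2.7.** *A cheapest local solution can be found in time $n^{K^{O(1)}}$.*

*Proof.* Let $V'$ consist of the points of $V$ in $Q^{2r_{i+1}}$ or on the boundary of the hull. On $V'$, the graph $A$ has $K^{O(1)}$ components. Represent $B$ by a triangulation of $V'$ that contains it, with each edge labelled as in or out of $B$.

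Guess labelled edges that connect the components of $A$. For each isolated point of $A$, guess an incident edge of $B$, or that there is none. The remaining faces are weakly simple polygons.

The number of corners of $B$ at a non-isolated point is its degree, less one on the boundary of the hull. The finished corners belong to triangles that are empty in $V$ and have all three sides labelled in. So, given the guesses, $\varphi$ is a constant plus a sum of terms, each depending on one labelled edge or triangle. The polygon dynamic program [8, 10], indexed by a diagonal and its label, minimizes this sum. ∎

**Choosing states.** Level-0 cells have value 0 in every state. For a higher cell and a state, the value is the minimum, over compatible states of the children, of their total value plus the cheapest local cost. Give the level-$L$ cells the empty state, and let $\Phi$ be their total value. Tracing back gives a state for every cell, and a local solution $B_Q$ for every cell above level 0.

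A kept edge of a cell crosses no allowed edge of another cell of the same or a lower level. For descendants this follows from compatibility, and for other cells from deepness. In particular, $E$ and the kept edges form a graph.

**Assembly.** Start with this graph as $G$. For $i=1,\dots,L$, colour the level-$i$ grid with colours $0,1,2,3$ so that cells of the same colour do not touch. For each colour $k$ in turn, apply Lemma 2.6 to $G$ with
$$\rho=600^k\rho_i,\qquad B=\{e\in G:|e|>\rho\}\ \cup\bigcup_{Q\text{ of level $i$ and colour }k}B_Q.$$
The lemma applies. All edges added so far have length at most $\rho$. So the edges of $G$ longer than $\rho$ are hull edges or are kept at levels at least $i$, and they cross no edge of any such $B_Q$. Also, the edges of $B_Q$ longer than $\rho$ are already in $G$.

After level $L$, complete $G$ to a triangulation arbitrarily.

### 2.4. Part (iv): bounding the cost

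**Lemma 2.8.** *The output has length at most $\|E\|+\Phi+\varepsilon\Delta$.*

*Proof.* Let $n_i$ be the number of unfinished points after level $i$, and put $n_0=n$. Edges added at level $i+1$, or in the final completion when $i=L$, join such points. By planarity there are at most $3n_i$ of them, and each has length at most $c_0\rho_{i+1}$. For $i=0$ they total at most $\varepsilon\Delta$.

For $i\ge1$, let $k_i$ be the number of edges kept at levels above $i$. At points of $Q^{r_{i+1}}$, the graph $B$ used for $Q$ differs from $B_Q$ only by such edges. Each end of such an edge adds at most one unfinished corner, and lies in at most four sets $Q^{r_{i+1}}$. By Lemma 2.6,
$$n_i\le C\Bigl(8k_i+\sum_{Q\text{ of level }i}\mathrm{unf}(B_Q,Q^{r_{i+1}})\Bigr).$$
Multiply by $3c_0\rho_{i+1}$ and sum over $i$. An edge kept at level $l$ contributes at most $24c_0C\sum_{i<l}\rho_{i+1}\le P\rho_l$. So $\Phi$ pays for these terms and for the kept edges. ∎

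**Lemma 2.9.** *The expectation of $\|E\|+\Phi$ is at most $(1+O(\varepsilon))\|T\|$.*

*Proof.* We exhibit states and local solutions. For a level-$i$ cell $Q$, take $O(K^4)$ disks of radius $2r_{i+1}$ such that every segment in $Q^{2r_{i+1}}$ of length at most $r_{i+1}$ lies in one of them. Let the state $O_Q$ be the union of their shields.

Then $O_Q$ consists of edges of $T$ longer than $2r_{i+1}$, so it is empty at level $L$. No allowed edge crosses an edge of $T$ of length at least $\sigma_{i+1}$. Since $\sigma_i\le r_{i+1}$, these states are compatible.

Let $i\ge1$. Let $E_Q$ be the set of edges of $T$ with length in $(\sigma_i,r_{i+1}]$ and both ends deep in $Q$. They are allowed, and they cross no edge allowed for a child. They also cross no edge of $A$, because an edge of $A$ that crossed one would be allowed for a child.

Apply Lemma 2.6 with $\rho=\sigma_i$ to
$$G=A\cup E_Q\cup O_Q,\qquad B=E\cup E_Q\cup O_Q\cup\{e\in T:|e|\le\sigma_i\}.$$
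From the result $H$, delete the non-hull edges that are not allowed. The repair adds only edges of length at most $\rho_i$. So what remains is a local solution, and its kept edges belong to $E_Q$.

Call an edge $e\in T$ *costly at level $i$* if either

- $|e|>r_{i+1}/2$, or
- $|e|>\sigma_i$ and an end of $e$ is within $10r_{i+1}$ of a level-$i$ grid line.

Each unfinished corner of $B$ at a point $v\in Q^{2r_{i+1}}$ contains a corner of a triangle of $T$ with a side missing from $B$. If this triangle has a side longer than $r_{i+1}$, then one of its sides at $v$ is costly. Otherwise the missing side is costly and lies in $Q^{3r_{i+1}}$.

The deletions create further unfinished corners only from triangles of $H$ that lose a side. Such a triangle at $v\in Q^{r_{i+1}}$ has a side longer than $r_{i+1}$, and hence a side at $v$ longer than $r_{i+1}/2$. That side is a costly edge of $T$.

By Lemma 2.6, the local solutions at level $i$ therefore have $O(1)$ counted corners per costly edge. Now fix $e\in T$. It is kept at most once. Beyond $|e|$, it is charged in two ways.

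- It pays $O(\rho_i)$ for each $i$ with $r_i<2|e|$. This covers the surcharge for being kept, and the first way of being costly. Any fixed power-of-two multiple of $2^jr_0$ is one of the $r_i$ with probability at most $1/\nu$. So the expected total is $O(\mu|e|/\nu)=O(\varepsilon|e|)$.
- At the level, if any, with $\sigma_i<|e|\le r_{i+1}/2$, it is costly with probability $O(K^{-2})$. It then pays $O(\rho_{i+1})=O(K|e|)$. The expectation is $O(|e|/K)=O(\varepsilon|e|)$.

Summing over $e$ proves the lemma. ∎

Lemmas 2.2, 2.8 and 2.9 give expected length $(1+O(\varepsilon))\mathrm{OPT}$. There are polynomially many choices of $j$ and of the origin, so we try them all and return the shortest result. Rounding lengths in $\varphi$ up to multiples of $\varepsilon\Delta/n$ avoids comparing sums of square roots, at additional cost $O(\varepsilon\Delta)$.

There are $O(n\log n)$ cells, each with $n^{K^{O(1)}}$ choices of states for itself and its children. Since $K=2^{O(1/\varepsilon^3)}$, this proves Theorem 2.1. ∎

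## 3. Integrality gap is below 4.96

Put $\delta=\sqrt{15}/8$ and $\beta=1+2\delta$.

**Theorem 3.1.** *For every instance and every fractional triangulation $X$, some triangulation has length at most $(2+2/\ln\beta)\,c(X)<4.96\,c(X)$.*

We add edges in rounds, always staying ahead of the weight that $X$ puts on short edges. Part (i) gives a criterion for being ahead, Part (ii) describes one round, and Part (iii) sums the cost.

### 3.1. Part (i): counting fractional edges

A *corner cut* is a segment that joins interior points of the two sides of a convex corner, such that the triangle it cuts off lies in the face. A potential edge is *harmless* for a graph $H$ if every component of its intersection with an unfinished face is a corner cut.

**Lemma 3.2.** *The harmless edges have total weight at most $|H|$ in $X$.*

*Proof.* Let that weight be $W$. The pairs $(t,e)$, where $e$ is a harmless side of the triangle $t$, have total weight $2W-|E|$. There are $2|H|-|E|$ corners at non-isolated points. We assign the pairs to these corners so that each corner receives weight at most 1.

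Let a corner at $x$ have first side $xa$ and second side $xb$, in counterclockwise order. An edge *cuts* this corner if the corner is convex, the edge crosses $xb$, it crosses $xa$ or ends at $a$, and the triangle cut off lies in the face. Write $t=pqc$ counterclockwise, with $e=pq$.

*Case A: some edge of $H$ at $p$ runs along $e$ or enters $t$.* Take the last such edge counterclockwise. Assign the pair to the corner at $p$ that has this edge as its first side.

*Case B: there is no such edge.* As $e$ is harmless, it starts inside a finished triangle and crosses its opposite side. In order from $p$, the edges of $H$ crossing $e$ are of three kinds: those crossing $pc$, those ending at $c$, and those crossing $qc$. The first is not of the third kind, since otherwise the finished triangle would contain $c$.

Let $g$ be the last edge of the first two kinds, and consider the piece of $e$ just after $g$. If it ends on an edge of the third kind, it is a corner cut. The corner's vertex is on the side of $e$ away from $t$, since otherwise the triangle cut off would contain $c$. If instead the piece ends at $q$, it lies in a finished triangle.

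Either way, $e$ cuts a corner whose second side is $g$, with $t$ on the far side of $e$. Assign the pair to this corner. No other side of $t$ cuts it: $qc$ does not cross its second side, and $pc$ misses its first side.

Now fix a corner at $x$. For each edge that cuts it, the triangles on the near and far sides have equal weight. A triangle is on the near side of at most one such edge. If it is on the near side of one, then either it has $x$ as a vertex, in which case we call it *innermost*, or it is on the far side of another such edge. Summing these balances shows that the Case B weight is at most the weight of the innermost triangles.

The innermost triangles and the Case A triangles all contain a generic point near $x$, next to the first side. The two families are disjoint, because the second side enters the former and not the latter. By (1), their total weight is at most 1. ∎

### 3.2. Part (ii): one round

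**Lemma 3.3.** *Let $A$ be a graph whose non-hull edges have length at most $R$, and which has no diagonal of length at most $R$. There are nested graphs $H_\tau\supseteq A$, for $0<\tau\le\delta R$, such that the non-hull edges of $H_\tau$ have length at most $R+2\tau$, and every potential edge shorter than $\tau$ is harmless for $H_\tau$.*

A *spoke* is a segment shorter than $\delta R$, in an unfinished face of $A$, from a corner $v$ to an interior point $z$ of a non-hull side $s=xy$. Name the ends so that $|xz|\le|zy|$. By Fact 1.2(b), the path $vzx$ pulls taut to a convex chain of sides from $v$ to $x$, inside the triangle $vzx$. The spoke *encloses* these sides, and $s$ is their *support*. The two sides of an edge are treated separately.

**Lemma 3.4.** *The polygon bounded by the chain, $s$ and $vy$ lies in the face, and $vy$ is a diagonal. Moreover, $|s|>R/2$, the triangle $vzx$ has diameter at most $R/2$, and every vertex of the chain other than $x$ has a spoke to $z$.*

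*Proof.* Suppose the triangle $vzy$ contains other points of $V$. The one farthest from the line $vy$, say $q$, sees $z$. The path $qzx$ has length at most $\max\{|vz|,|zy|\}+|zx|\le R$. Pulled taut, it crosses the spoke, contradicting Fact 1.2(b).

So the polygon lies in the face. If $vy$ were an edge, the polygon would be a whole face of diameter at most $R$. It would then have no diagonal and would be finished. Hence $vy$ is a diagonal, and $|vy|>R$. It follows that $|zy|>R-\delta R>R/2$ and $|xz|<\delta R$.

Let $\alpha$ be the angle $vxy$. If $\alpha\ge\pi/2$, then $|vx|\le|vz|<R/2$. Otherwise $|vy|>R\ge|s|$ gives $\cos\alpha<|vx|/(2R)$. Thus
$$\delta R>|vx|\sin\alpha>|vx|\sqrt{1-|vx|^2/(4R^2)}.$$
The right side increases for $|vx|\le R$ and equals $\delta R$ at $|vx|=R/2$. So again $|vx|<R/2$.

Finally, each vertex of the chain sees $z$, at distance at most $\max\{|vz|,|xz|\}<\delta R$. ∎

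**Lemma 3.5.** *Let $c$ be a component of the intersection of a potential edge shorter than $\tau\le\delta R$ with an unfinished face of $A$. Then $c$ cuts off from the face a polygon $D$ whose points of $V$ are pairwise within distance $R$. Every side of $A$ lying wholly on the boundary of $D$ is enclosed by a spoke shorter than $\tau$.*

*Proof.* If an end of $c$ is a corner, then $c$ is a spoke. Take $D$ to be the region between it and its chain.

Otherwise, turn $c$ slightly so that it is parallel to no potential edge. Translate it, with its ends sliding along the same two sides, in a direction in which its length does not increase. Stop when it first meets a point $v\in V$. If it shrinks to $v$, let $D$ be the swept triangle.

If not, the segment now consists of one or two spokes from $v$. If their chains lie beyond the swept strip, let $D$ be the strip together with the regions between these spokes and their chains.

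A chain cannot enter the strip. So the only alternative is that $v$ is an end of one of the two sides, and the chain starts along that side. Then $c$ lies in the region between the spoke and its chain, and cuts $D$ off from that region.

In every case, the points of $V$ in $D$ are within $R/2$ of $v$, by Lemma 3.4. ∎

*Proof of Lemma 3.3.* Each side longer than $R/2$ has a *front*, initially the side itself. Let $\tau$ grow from 0 to $\delta R$. Whenever a spoke shorter than $\tau$ encloses sides that are not yet *absorbed*, its support absorbs them one at a time, moving outward. If the front is $uw$ and the side absorbed is $uu'$, the front becomes $u'w$, and we add $u'w$ to the graph.

Enclosed sides have length at most $R/2$, and supports are longer. So a maximal sequence of short sides is absorbed only from its two ends, and the process is well defined. Let $H_\tau$ be the graph at time $\tau$. Both ends of a front are within $\tau$ of its support, which gives the length bound.

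We next show that $H_\tau$ is a graph. A front $uw$, its support $s=xy$ and the sides absorbed so far bound a *pocket*. Here $u$ is on the chain from $x$, and $w$ is on the chain from $y$. We claim that *the pocket lies in the face, and contains no point of $V$ except its vertices*.

If $u=x$ or $w=y$, this is Lemma 3.4. Otherwise $|ux|,|wy|\le R/2$ and $|uy|,|wx|>R$. So $xywu$ is a convex quadrilateral, whose diagonals meet at a point $o$. By Lemma 3.4, only the triangle $uow$ needs checking.

Suppose it contains other points of $V$, and let $q$ be the one farthest from the line $uw$. Apart from $q$ itself, the triangle $qxy$ then meets only $s$ and the two chains. The point $q$ is within $\delta R$ of $s$, because $u$ and $w$ are. Walk from $q$ toward the nearest point of $s$ until reaching a side. Continue along that side, for at most $R/2$, to an end other than $u$ or $w$.

This path lies in the pocket and is shorter than $R$. Pulled taut, it stays in the pocket and runs along the boundary of the face. So it passes through $u$ or $w$. But the pocket's angles there are convex, a contradiction. This proves the claim.

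A front that meets the interior of a pocket can cross the pocket's own front at most once, and it crosses no side of $A$. So it must end at a corner whose two sides both belong to that pocket. Since each side is absorbed only once, the two fronts have the same support. Fronts with the same support are nested. Hence no two fronts cross, and each absorbed side bounds a finished triangle $uu'w$.

Finally, take a piece of a potential edge shorter than $\tau$ in an unfinished face of $H_\tau$. It lies in a segment $c$ as in Lemma 3.5, which cuts off a polygon $D$. Added edges are longer than $R$, so none has both ends in $D$. Each one that enters $D$ therefore crosses $c$ and ends at a vertex of $D$.

These edges cut $D$ into polygons, one of which is adjacent to our piece and lies in its unfinished face. No side of that polygon is a whole edge of $H_\tau$, because the whole sides of $D$ have been absorbed. So the polygon is a triangle formed by the piece and two partial edges. That is, the piece is a corner cut. ∎

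### 3.3. Part (iii): bounding the cost

Choose $\xi$ uniformly from $[0,1)$, and put $R_i=\beta^{i+\xi}$. Start with the graph $E$, at an index $i$ for which $R_i$ is less than every distance in $V$.

In round $i$, add diagonals of length at most $R_i$ as long as possible. Then add the edges of the graphs $H_\tau$ from Lemma 3.3, in order of increasing $\tau$. All non-hull edges now have length at most $(1+2\delta)R_i=R_{i+1}$, so the next round can begin. Once $R_i\ge\Delta$, we have a triangulation.

Let $m$ be its number of non-hull edges. Summing the angles at all points shows that the triangles of $X$ have total weight equal to the number of triangles in a triangulation. Hence the non-hull edges have total weight $m$ in $X$.

For $x\in(0,m]$, let $\ell(x)$ be the least length such that the non-hull edges of at most that length have weight at least $x$. Then
$$c(X)=\|E\|+\int_0^m\ell(x)\,dx.$$

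Fix $x$, and let $i$ be the first round with $\delta R_i>\ell(x)$. For every $\tau\in(\ell(x),\delta R_i]$, Lemmas 3.2 and 3.3 show that $H_\tau$ has at least $\lceil x\rceil$ non-hull edges. So the $\lceil x\rceil$th edge inserted has length at most $R_i+2\ell(x)$.

The logarithm to base $\beta$ of $\delta R_i/\ell(x)$ is uniform on $(0,1]$. Therefore
$$\mathbb E[R_i]=\frac{\ell(x)}{\delta}\cdot\frac{\beta-1}{\ln\beta}=\frac{2\ell(x)}{\ln\beta}.$$
Integrating over $x$, the expected length of the triangulation is at most $(2+2/\ln\beta)\,c(X)$. Since $2+2/\ln\beta=4.953\ldots$, this proves Theorem 3.1. ∎
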